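\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{question}{Question}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\newcommand{\Mbar}{\overline{\mathcal M}}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\one}{\mathbf 1}
\newcommand{\FZ}{\mathsf{FZ}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\br}[1]{\langle #1\rangle}
\begin{document}

\title{On the completeness of the Faber--Zagier relations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\cI$ be the ideal in the tautological ring of $\Mbar_{g,n+1}$ generated by the
tautological boundary classes and one cotangent line class. For all $g\geq 1$ and
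$n\geq 0$, and in every degree, we show that the quotient by $\cI$ is presented by the
relations of Faber, Zagier and Pixton. The quotient is the same in Chow, in cohomology and
modulo numerical equivalence. As a consequence, every relation among the kappa classes of
$\mathcal M_g$ which extends tautologically to $\Mbar_g$ is a combination of Faber--Zagier
polynomials satisfying the Faber--Zagier inequality, with no condition on the parity.
\end{abstract}
\maketitle

\section{Introduction}
Let $\Mbar_{g,n+1}$ be the moduli space of stable complex curves of genus $g\geq 1$ with
markings $0,1,\dots,n$. Write $\psi_0,\dots,\psi_n$ for the cotangent line classes and
$\kappa_j$ for the kappa classes of \cite{AC}, so that $\kappa_0=2g-1+n$. The tautological
ring $R^*(\Mbar_{g,n+1})$ is spanned by the \emph{decorated graphs}, that is, by the
push-forwards of monomials in $\kappa$ and $\psi$ classes from the strata \cite{GP}. The
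decorated graphs with at least one edge span the ideal $R^*(\partial)$ of tautological
boundary classes. Set
\[
\cI=R^*(\partial)+\psi_0\,R^*(\Mbar_{g,n+1})\qquad\text{and}\qquad
\mathsf P=\Q[\kappa_1,\kappa_2,\dots,\psi_1,\dots,\psi_n].
\]
The graded ring $\mathsf P$ maps onto $R^*(\Mbar_{g,n+1})/\cI$. We determine the kernel.

Consider the series
\[
A=\sum_{i\geq 0}\frac{(6i)!}{(3i)!(2i)!}z^i,\qquad
B=\sum_{i\geq 0}\frac{6i+1}{6i-1}\,\frac{(6i)!}{(3i)!(2i)!}z^i,
\]
and put $C_{3i}=z^iA$ and $C_{3i+1}=z^iB$. Indices of $C$ are always understood to be
$\not\equiv 2 \bmod 3$. For series $T,W_1,\dots,W_n$ in $z$, with $T(0)$ invertible, define
\[
\Phi(T;W_1,\dots,W_n)=T(0)^{-\kappa_0}
\exp\Big(-\sum_{j\geq 1}\kappa_j\,[z^j]\log\frac{T}{T(0)}\Big)\prod_{a=1}^nW_a(\psi_a).
\]
For a partition $\mathbf m$ and a sequence $\mathbf j=(j_1,\dots,j_n)$, the
\emph{Faber--Zagier polynomial} $\FZ^d(\mathbf m,\mathbf j)\in\mathsf P^d$ is the degree $d$
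part of the coefficient of $\prod_i t_{m_i}$ in
$\Phi(A+\sum_{j>0}t_jC_j;\,C_{j_1},\dots,C_{j_n})$. Let $\FZ^d_{g,n}$ be the span of those
which satisfy the inequality
\begin{equation}\label{eq:ineq}
3d>g+\sum_i m_i+\sum_a j_a .
\end{equation}
This span does not depend on the value assigned to $\kappa_0$. Call a class
\emph{numerically trivial} if it pairs to zero with every tautological class.

\begin{theorem}\label{thm:main}
Fix $g\geq 1$ and $n,d\geq 0$. For $P\in\mathsf P^d$ the following are equivalent.
\begin{enumerate}
\item $P$ belongs to $\FZ^d_{g,n}$.
\item The class of $P$ belongs to $\cI$.
\item The class of $P$ is the sum of an element of $\cI$ and a numerically trivial class.
\end{enumerate}
Thus $R^*(\Mbar_{g,n+1})/\cI\simeq\mathsf P/\FZ^*_{g,n}$, both in Chow and in cohomology.
\end{theorem}

For curves with no markings we obtain the following statement.

\begin{theorem}\label{thm:Mg}
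Let $g\geq 2$ and let $P$ be a kappa polynomial of degree $d$. Suppose that on $\Mbar_g$ it
equals a tautological boundary class in Chow, in cohomology, or just numerically. Then $P$ is
a linear combination of Faber--Zagier polynomials which satisfy \eqref{eq:ineq}.
\end{theorem}

The Faber--Zagier relations on $\mathcal M_g$ are the polynomials of Theorem~\ref{thm:Mg}
(with $\kappa_0=2g-2$) for which the two sides of \eqref{eq:ineq} have opposite parity. They
were proved by Pandharipande and Pixton, who conjectured that there are no other relations
\cite{PP}. This is known in the stable range $d\leq g/3$ \cite{Bo}. In all degrees it is
known only for $g\leq 23$ and for $g=25$, where Pixton recently disproved Faber's Gorenstein
conjecture \cite{Fa,Pi2}. Pixton's extension of the relations to $\Mbar_{g,n}$ \cite{Pi1} was
proved in \cite{PPZ,Ja1}, and Janda showed that it contains every relation produced by the
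cancellation of poles in a generically semisimple cohomological field theory \cite{Ja2}.
Pixton conjectured that his relations are complete as well. This fails in cohomology
\cite{CKP}, and a counterexample in Chow is given in \cite{OA}. By Theorem~\ref{thm:main},
the conjecture is nevertheless true modulo $\cI$.

Our starting point was the question of Eftekhary and Setayesh \cite{ES}, who ask whether kappa
classes are detected by their integrals over boundary strata. The equivalence of (2) and (3)
is a detection theorem of this type for the quotient by $\cI$, with all tautological classes
allowed as tests.

Here is the plan of the proof. Given a linear functional $\mu$ on $\mathsf P^d$ which kills
$\FZ^d_{g,n}$, we look for a tautological class which pairs to zero with $\cI$ and induces
$\mu$. In Section~\ref{sec:cohft} we turn $\mu$ into a function $f_\mu$ of a semisimple
cohomological field theory. The class exists if $f_\mu$ is a contraction of correlators. The
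hypothesis on $\mu$ says only that $f_\mu$ has no pole at one degeneration, of type $A_2$. To
exploit it, we build a \emph{polynomial} ring of contractions of correlators which contains
every function of this form without such a pole.

In Section~\ref{sec:DR} double ramification cycles give a deformation $\cS$, with parameter
$K$, of the ring of these contractions. An element of $\cS$ which vanishes at $K=0$ may be
divided by $K$ in $\cS$. In Section~\ref{sec:model} we apply this division to the integrals
and the jets of a formal curve, and obtain the generators of the polynomial ring. The jets
have to be taken with respect to a special parameter. In Section~\ref{sec:arc} we show that
the parameter may be chosen so that all jets belong to $\cS$.

The result falls short of the Faber--Zagier conjecture in two respects. First, it concerns
relations whose boundary terms are tautological. All relations are of this kind if the
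exactness conjecture of Faber and Pandharipande \cite[Conjecture 2]{FP} holds. Second, the
parity condition is lost when $\psi_0$ is set to zero. This leaves the following question.

\begin{question}
In Theorem~\ref{thm:Mg}, is it enough to use the polynomials for which the two sides of
\eqref{eq:ineq} have opposite parity?
\end{question}

\section{Semisimple theories and the tautological vectors}\label{sec:cohft}
The assertions to be proved are linear, and we use complex coefficients from now on.

\subsection{The graph sums}
A \emph{frame} consists of $V=\C^N$ with its standard bilinear form $\eta$, a vector
$\one\in V$, and series $U_1,\dots,U_N\in V^*[[z]]$ such that
\[
\eta\big(U_i(z),U_j(-z)\big)=\delta_{ij}\qquad\text{and}\qquad
\theta_i:=T_i(0)\neq 0,\quad\text{where } T_i:=U_i(\one)\in\C[[z]].
\]
The covectors $\chi_i=\theta_i^{-1}U_i|_{z=0}$ are the characters of a semisimple product
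$\circ$ on $V$ with unit $\one$, and $\eta(a,b)=\sum_i\theta_i^2\chi_i(a)\chi_i(b)$.

Let $\Omega_{h,m}(v_1,\dots,v_m)$ be the sum over the stable graphs $\Gamma$ of $\Mbar_{h,m}$,
weighted by $1/|\mathrm{Aut}\,\Gamma|$, and over the colourings of their vertices by
$1,\dots,N$, with the following decorations:
\begin{itemize}
\item $\theta_i^{-\kappa_0}\exp\big(-\sum_{j\geq1}\kappa_j[z^j]\log(T_i/\theta_i)\big)$ at a
vertex of colour $i$;
\item $U_i(v_a)(\psi_a)$ at the leg $a$, if its vertex has colour $i$;
\item $\big(\delta_{ij}-\eta(U_i(\psi),U_j(\psi'))\big)/(\psi+\psi')$ at an edge joining the
colours $i$ and $j$.
\end{itemize}
This is Givental's formula, the $U_i$ being the rows of $R^{-1}$. It defines a cohomological
field theory with unit $\one$; see \cite{Gi1,Te} and \cite[Section 2]{PPZ}.

\begin{lem}\label{lem:span}
Fix $D$. The truncations of the sums $\Omega_{g,n+1}(v_0,\dots,v_n)$, for all frames and all
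vectors, span the formal vector space on the decorated graphs of degree at most $D$.
\end{lem}
\begin{proof}
First allow a finite set of colours with arbitrary polynomial data: $T_i$ with
$T_i(0)\neq 0$, leg terms $W_{i,a}(z)$, and edge terms $E_{ij}(z,z')=E_{ji}(z',z)$. Given a
decorated graph, give its vertices distinct colours and extract the corresponding monomial in
the $\theta_i^{-1}$ and the coefficients of $\log T_i$, $W_{i,a}$ and $E_{ij}$. We obtain a
nonzero multiple of the given graph, plus graphs with more vertices. By descending induction
on the number of vertices, these more general sums span.

Each of them is a limit of sums attached to frames. Indeed, for large $N$ choose
$U_i\in V^*[z]$, with linearly independent coefficients, such that
$\eta(U_i(z),U_j(z'))=\delta_{ij}-(z+z')E_{ij}$. Choose vectors with $U_i(\one)=T_i$ and
$U_i(v_a)=W_{i,a}$, and a vector $\nu\neq 0$ with all $U_i(\nu)=0$. Complete the $U_i$ to an
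orthonormal basis for $\eta(U(z),U'(-z))$ by the Gram--Schmidt process, in such a way that no
new constant term vanishes on $\nu$. Replace $\one$ by $\one+\lambda\nu$ and let
$\lambda\to\infty$. For a new colour, $\theta_j\to\infty$ and $T_j/\theta_j$ converges. Since
$\kappa_0>0$ at every vertex, the new colours disappear in the limit.
\end{proof}

\subsection{The tautological vectors}
We consider functions of a frame, of any rank, and of vectors $v_0,v_1,\ldots\in V$. Take a
tensor $\int_{\Mbar_{h,m}}\beta\,\Omega_{h,m}$ with $\beta$ tautological, fill all slots but
one with $\one$ or with some of the $v_j$, and identify $V^*$ with $V$. The span $\cV$ of the
resulting $V$-valued functions is the space of \emph{tautological vectors}. Leaving two slots
empty gives the \emph{tautological endomorphisms}. By the gluing axioms, contracting two slots
amounts to pushing $\beta$ forward along a gluing map. In particular, these notions are
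preserved by composition and by substitution of tautological vectors for the $v_j$.

Let $\cE$ be the ring of scalar functions of a frame, the $v_j$ and a colour $i$, which in each
rank are polynomials in the coordinates and the $\theta_j^{-1}$. We drop $i$ from the
notation, and write $\chi(a),\theta\in\cE$ and $T,U(v)\in\cE[[z]]$. For a functional $\mu$ on
$\mathsf P^d$, extended by zero to the other degrees, set
\[
f_\mu=T(0)^{-1}\,\mu\big(\Phi(T;U(v_1),\dots,U(v_n))\big)\in\cE.
\]

\begin{lem}\label{lem:reduce}
If $f_\mu=\chi(a)$ for some $a\in\cV$, then $\mu(P)=0$ for every $P$ which satisfies
condition (3) of Theorem~\ref{thm:main}.
\end{lem}
\begin{proof}
Extend $\mu$ to a functional $\tilde\mu$ on the formal decorated graphs, which vanishes on
graphs having an edge or a factor $\psi_0$. Then
\[
\eta(a,v_0)=\sum_i\theta_i^2\chi_i(v_0)\,(f_\mu)_i
=\tilde\mu\big(\Omega_{g,n+1}(v_0,\dots,v_n)\big).
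\]
On the left we may keep only the terms which are linear in each of $v_0,\dots,v_n$ and involve
no other $v_j$. Under $\one\mapsto\lambda\one$, such a term of genus $h$ is multiplied by
$\lambda^{1-2h-n}$, so we may keep only the terms of genus $g$. The slots filled with $\one$
are removed by forgetful push-forward. Thus
$\tilde\mu(\Omega_{g,n+1})=\int\beta\,\Omega_{g,n+1}$ for one tautological class $\beta$ and
all frames. By Lemma~\ref{lem:span}, $\tilde\mu$ is the pairing with $\beta$. Hence $\beta$
pairs to zero with $\cI$, and $\mu(P)=\int\beta P=0$.
\end{proof}

We also need the shift of a theory along its Frobenius manifold. For $a\in V$ let $\partial_a$
be the vector field on frames which fixes $\one$ and the $v_j$ and satisfies the flatness
equation
\begin{equation}\label{eq:flat}
z\,\partial_aU(v)=\chi(a)\,U(v)-U(a\circ v),\qquad v\in V.
\end{equation}
These vector fields commute, and $\partial_a\Omega_{h,m}$ is the forgetful push-forward of
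$\Omega_{h,m+1}(\dots,a)$; see \cite{Gi1} and \cite[Section 7]{Te}. We extend the notation
linearly to $V$-valued functions $a$. If $a\in\cV$, then $\partial_a$ preserves $\cV$.

\section{Double ramification cycles and a flat deformation}\label{sec:DR}
\subsection{The bracket series}\label{sub:bracket}
Extend $U$ to $V[z]$ by $z$-linearity. With $(c)_j=c(c+1)\cdots(c+j-1)$, put
\[
\phi_v=\sum_{j\geq 0}\frac{[z^j]U(v)}{(3/2)_j}\,x^{j+1/2},\qquad k=\phi_\one,\qquad K=k^2,
\qquad \br{v}=\frac{\phi_v}{k}.
\]
The $\phi_v$ are Givental's period vectors \cite{Gi2}, and $(x,k)$ is the local spectral curve
of \cite{DOSS}. Note that $d\phi_{zv}=\phi_v\,dx$. Since $K=\theta^2x+\cdots$, we may regard
$x$ and $\br v$ as elements of $\cE[[K]]$. For $v\in V$ we have $\br v\equiv\chi(v)$ modulo
$K$. We extend the bracket $K$-linearly.

Using the double ramification cycles, define endomorphisms $H_v$, linear in $v\in V[z]$, by
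\[
\eta(H_{z^jv}\,a,b)=\sum_{h\geq 0}(8K)^h\int_{\Mbar_{h,3}}
\lambda_h\,\mathrm{DR}_h(0,1,-1)\,\psi_1^j\,\Omega_{h,3}(v,a,b).
\]

\begin{prop}\label{prop:eigen}
The $H_v$ commute, and their joint eigenvalues are $\br v_1,\dots,\br v_N$.
\end{prop}
\begin{proof}
The Hamiltonians of the double ramification hierarchy of $\Omega$ Poisson commute \cite{Bu}.
They begin with quadratic terms, given by the $H_v$. The quadratic part of this statement is
$[H_v,H_w]=0$.

Let $c_h=|\mathsf B_{2h+2}|/(2\,(2h+2)!)$, with $\mathsf B_j$ the Bernoulli numbers, and let
\[
\Upsilon=\lambda_{h+1}\lambda_h\sum_{a=1}^m\prod_{b\neq a}\psi_b\in R^*(\Mbar_{h+1,m}).
\]
We use three known facts. The class $\Upsilon$ vanishes on the boundary
\cite[Proposition 2.1]{BSZ}. Next, glue $m$ classes $\lambda_{h_a}\mathrm{DR}_{h_a}(0,1,-1)$
into a necklace, sum over $\sum h_a=h$, and average over the cyclic orders. In cohomology the
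result is $\Upsilon/(c_h(2h+m)!)$. This is \cite[Proposition 2.1]{BSS}, which rests on work of
Oberdieck and Pixton. Finally, Faber's formula (see \cite{Fa,BSS}) reads
\[
\int_{\Mbar_{h+1,m}}\lambda_{h+1}\lambda_h\prod_a\psi_a^{d_a}
=\frac{c_h\,(2h+m-1)!}{4^h\prod_a(2d_a-1)!!}
\]
if $\sum d_a=h+m-1$ and at most one $d_a$ is zero.

By the second fact, the coefficient of $K^h$ in $\mathrm{tr}(H_{w_1}\cdots H_{w_m})$ is an
integral against $\Upsilon$. By the first, only the graph without edges contributes. Its kappa
classes are produced by $l$ further markings, with insertions $\psi(1-T(\psi)/\theta)$ and
weight $1/l!$. By the third fact, each colour contributes
\[
\sum_{l\geq 0}\frac{(2h+m+l-1)!}{\theta^{2h+m}\,(2h+m)!\,l!}
\sum_{\mathbf j}\Big(\sum_{a\leq m}(2j_a+1)\Big)
\prod_{a\leq m}\frac{[z^{j_a}]U(w_a)}{(3/2)_{j_a}}
\prod_{a>m}\frac{-[z^{j_a}]T}{\theta\,(3/2)_{j_a}},
\]
where $j_1+\dots+j_{m+l}=h$ and $j_a\geq 1$ for $a>m$. By the binomial series this equals
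\[
\frac{1}{2h+m}\,\mathop{\mathrm{Res}}_{\sqrt x=0}
\frac{d(\phi_{w_1}\cdots\phi_{w_m})}{k^{2h+m}}=[K^h]\,\br{w_1}\cdots\br{w_m}.
\]
Modulo $K$ the $H_v$ have the $N$ distinct joint eigenvalues $\chi_i$, so they are
simultaneously diagonalizable over $\C[[K]]$. The traces of all their products determine the
joint eigenvalues, by the linear independence of characters.
\end{proof}

Define $\cS=\{\br a\ |\ a\in\cV[[K]]\}\subset\cE[[K]]$. Its reduction modulo $K$ is
$\chi(\cV)$.

\begin{cor}\label{cor:S}
$\cS$ is a $K$-adically closed subring, it contains $\br{z^jv}$ for all $v\in\cV$, and
\begin{equation}\label{eq:sat}
\cS[K^{-1}]\cap\cE[[K]]=\cS.
\end{equation}
\end{cor}
\begin{proof}
The map $a\mapsto H_a\one$ is a series of tautological endomorphisms which begins with the
identity. It is therefore invertible on $\cV[[K]]$, and $\one$ is a cyclic vector. Hence every
series of tautological endomorphisms which commutes with all $H_v$ has the form $H_a$ with
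$a\in\cV[[K]]$. Apply this to $H_aH_b$ and to $H_{z^jv}$, and take eigenvalues. The remaining
claims hold because $K^j$ divides $\br a$ if and only if it divides $a$.
\end{proof}

\subsection{The differential equations}
Let $\partial_a$ act on $\cE[[K]]$ coefficientwise, and let a prime denote $d/dK$. For constant
$a,b\in V$ set
\[
y=\frac{3}{2K}\br{z\one},\qquad \br{a,b}=\partial_a\br b,\qquad \xi_a=\br a+2K\br a'.
\]
Then $y\equiv\theta^{-2}$ modulo $K$, and $y\in\cS$ by \eqref{eq:sat}. From \eqref{eq:flat} we get
\[
\partial_a\phi_{zv}=(\chi(a)+\partial_ax)\,\phi_v-\phi_{a\circ v},\qquad
x'\,\partial_a\phi_v=(\chi(a)+\partial_ax)\,\phi_v'-\phi'_{a\circ v}.
\]
The second equation for $v=\one$ shows that $\chi(a)+\partial_ax=\xi_a$. Together with
$\phi_{z\one}'=kx'$ this gives
\begin{align}
x'&=y+\tfrac23Ky', & \partial_a\br{zv}&=\xi_a\br v-\br{a\circ v},\label{eq:pde1}\\
\partial_ay&=3\br a', & 2Kx'\br{a,b}&=\xi_a\xi_b-\xi_{a\circ b}.\label{eq:pde2}
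\end{align}
In particular $\br{a,b}$ is symmetric. We extend it bilinearly to $a,b\in\cV[[K]]$, and let
$\cN$ be the $\cS$-module generated by $1$ and these series. It is also generated by $1$ and
the $\partial_a\cS$, and it contains $\cS'$ by \eqref{eq:pde2}. Let $\mathfrak d$ be the set of
$c\in\cS$ which are independent of the $v_j$ and satisfy $c\,\cN\subset\cS$.

\begin{lem}\label{lem:lift}
Suppose that $c_0\in\cS$ is independent of the $v_j$ and that
$c_0\br{v_1,v_2}\in\cS+K\cE[[K]]$. Then $c_0$ is congruent modulo $K$ to an element of
$\mathfrak d$.
\end{lem}
\begin{proof}
Write $y=3\br\zeta$ with $\zeta\in\cV[[K]]$, and put $\partial=d/dK-\partial_\zeta$. For
$b\in\cV[[K]]$ let $\tilde b=\partial b+\partial_b\zeta\in\cV[[K]]$. By \eqref{eq:pde2}, and
because the shifts commute,
\[
\partial\br b=\br{\tilde b},\qquad [\partial,\partial_b]=\partial_{\tilde b}.
\]
So $\partial$ preserves $\cS$ and $\cN$, and $\partial K=1$. The element
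$c=\sum_j(-K)^j\partial^jc_0/j!$ of $\cS$ is independent of the $v_j$, is congruent to $c_0$,
and is killed by $\partial$. Thus $\partial$ preserves $c\,\cN$.

Substituting tautological vectors for $v_1$ and $v_2$ shows that
$c\,\cN\subset\cS+K^j\cE[[K]]$ for $j=1$. Assume this for some $j\geq 1$, and write an element
of $c\,\cN$ as $F+K^jG$ with $F\in\cS$. Applying $\partial$ gives
$jK^{j-1}G\in\cS+K^j\cE[[K]]$, and so $G\in\cS+K\cE[[K]]$ by \eqref{eq:sat}. The inclusion
therefore holds for all $j$. Since $\cS$ is closed, $c\in\mathfrak d$.
\end{proof}

An \emph{arc} is a series $\gamma=K+\sum_{r\geq1}K_rs^r$, where the $K_r$ are power series in
$K$. For a power series $F$ in $K$ we define $F(\gamma)$ by Taylor's formula. A dot denotes
$d/ds$. We call $\gamma$ \emph{admissible} if
\[
\dot\gamma=\sum_{j\geq 0}s^j\,c_j(\gamma)\qquad\text{with all } c_j\in\mathfrak d.
\]
Any sequence $(c_j)$ determines an admissible arc, and $rK_r-c_{r-1}$ depends only on
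$c_0,\dots,c_{r-2}$. For $F\in\cS$ we have $\frac{d}{ds}F(\gamma)=\sum_js^j(c_jF')(\gamma)$
with $c_jF'\in\cS$. Induction on the power of $s$ gives the first of the inclusions
\begin{equation}\label{eq:adm}
\cS(\gamma)\subset\cS[[s]],\qquad \dot\gamma\cdot\cN(\gamma)\subset\cS[[s]],
\end{equation}
and the second one follows from it.

\section{The polynomial model}\label{sec:model}
This section is purely algebraic.

\subsection{The integrals and the jets}
Consider the ring
\[
\cU=\C[X_0^{\pm1},X_1,X_2,\dots,Y_0,Y_1,\dots,p_1,p_2,\dots][[K]].
\]
We allow several copies of the variables $Y_j$. All constructions are linear in these
variables and are repeated for each copy, so we do not display the extra index. Put
$y=\sum X_jK^j$ and $u=\sum Y_jK^j$. Define $x$ by $x'=y+\frac23Ky'$ and $x(0)=0$. With
$k=\sqrt K$, define the \emph{integrals} by
\[
I_0=1,\quad J_0=u,\qquad kI_j=\int_0^KkI_{j-1}\,dx,\qquad kJ_j=\int_0^KkJ_{j-1}\,dx.
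\]
Thus $I_1=\frac23Ky$. Given an arc $\gamma=\sum_{r\geq0} K_rs^r$, with $K_0=K$, the
\emph{jets} are $K_r$ and the coefficients of $y(\gamma)=\sum y_rs^r$ and
$u(\gamma)=\sum u_rs^r$.

The construction of Section~\ref{sub:bracket} attaches to any pair of series $T$ and $W=U(v)$
two series $y$ and $u=\br v$, and hence values of $X_j$ and $Y_j$. Under this specialization
$I_j=\br{z^j\one}$ and $J_j=\br{z^jv}$. We have $X_0=T(0)^{-2}$, and the other variables $X_j$,
$Y_j$ are related to the coefficients of $T/T(0)$ and $W/T(0)$ by an invertible triangular
substitution over $\C[X_0^{\pm1}]$. In this way $f_\mu$ becomes an element of $\cU$.

Homogeneity will refer to the number of factors $Y_j$ and to two more gradings:
\[
\begin{array}{c|cccc|cccc}
 &K&X_j&Y_j&p_r&I_j,\,J_j&K_r&y_r&u_r\\ \hline
\text{degree}&0&1&0&r&j&r&r+1&r\\
\text{dimension}&-1&j&j&2r-1&-j&r-1&r&r
\end{array}
\]
The \emph{weight} is twice the dimension minus the degree. The element $f_\mu$ has dimension
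$d$. Let $o$ be the point where $K=X_0=1$ and all other variables vanish. A homogeneous element
has a value at $o$, which is zero if the dimension is positive.

\begin{lem}\label{lem:interp}
Let $G$ be a polynomial of degree less than $n_1+n_2$ which vanishes to order $n_1$ at $1$. If,
for a fixed choice of sign, $\int_0^1G(t)(1-t)^jt^{\pm1/2}dt=0$ for all $j<n_2$, then $G=0$.
\end{lem}
\begin{proof}
Write $G=(1-t)^{n_1}G_1$. The hypothesis gives $\int_0^1(1-t)^{n_1}|G_1|^2t^{\pm1/2}dt=0$.
\end{proof}

\subsection{The $A_2$ chart}
\begin{lem}\label{lem:pade}
The first $L+1$ of the series $C_0,C_1,C_3,C_4,\dots$ are linearly independent modulo $z^{L+1}$.
\end{lem}
\begin{proof}
This is Gauss's continued fraction. Let
$G_j=z^j\,{}_2F_0\big(\tfrac16+\lceil\tfrac j2\rceil,\tfrac56+\lfloor\tfrac j2\rfloor;432z\big)$.
Comparing coefficients, $G_0=A$, $144\,G_1=A+B$, and $G_{j+1}-zG_j$ is a nonzero multiple of
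$G_{j+2}$. So the span of the first $j+1$ series contains $G_j$, which has order exactly $j$.
\end{proof}

Let $\Lambda$ be the polynomial ring over $\C(t_0)$ in variables $t_j$ $(j>0)$, $\tau_j$
$(j\geq0)$ and $\varepsilon_r$ $(r\geq1)$, where $j\not\equiv2\bmod 3$. Give $t_j$ and $\tau_j$
the weight $j$, give $\varepsilon_r$ the weight $3r-1$, and let $w$ have weight $-1$. The series
\begin{equation}\label{eq:chart}
T=\sum_jt_j\,w^{j-1/2}C_j(z/w^3),\qquad W=\sum_j\tau_j\,w^{j-1/2}C_j(z/w^3)
\end{equation}
specialize $X_j$ and $Y_j$ to elements of $\Lambda((w))$ of the same weight.

Define $\varphi$ by $432x=w^3\sin^2(3\varphi/2)$, and put $\omega=w\cos\varphi$ and
$\rho=w\sin\varphi$. The classical identity
\[
{}_2F_1\big(c,1-c;\tfrac32;\sin^2\vartheta\big)=\frac{\sin((2c-1)\vartheta)}{(2c-1)\sin\vartheta},
\]
for $c=\frac56$ and $c=\frac76$, shows that the transforms $\phi$ of $w^{-1/2}A(z/w^3)$ and
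$w^{1/2}B(z/w^3)$ are nonzero multiples of $w\sin\varphi$ and $w^2\sin2\varphi$. Since
$288\,dx=w^3\sin3\varphi\,d\varphi$, integration against $dx$ preserves the span of the
functions $w^{i+2l}\sin i\varphi$ with $l\geq 0$, $i>0$ and $3\nmid i$. Therefore the transform
of $w^{j-1/2}C_j(z/w^3)$ is $\rho$ times a form of degree $j$ in $\omega$ and $\rho$, which is
even in $\rho$.

It follows that $K$ is $\rho^2$ times a unit of $\Lambda[[\omega,\rho^2]]$. The \emph{chart} is
the ring
\[
\cC=\Lambda[[\omega,\rho^2]]=\Lambda[[\omega,K]]\subset\Lambda((w))[[K]].
\]
Modulo $K$ this is the inclusion $\Lambda[[w]]\subset\Lambda((w))$, so $\cC$ satisfies the
analogue of \eqref{eq:sat}. It contains all $I_j$ and $J_j$, and hence $y$. Modulo $K$, the
element $y$ is $\omega$ times a unit.

The derivation $d/d\omega$, taken with $w$ fixed, preserves $\cC$ because $\rho^2=w^2-\omega^2$.
Modulo $K$, the element $dK/d\omega$ is again $\omega$ times a unit. Call an arc, possibly
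truncated, \emph{regular} if $\omega(\gamma)=\sum\omega_rs^r$ has coefficients in $\cC$ and
$\omega_1$ is a unit. Then $\cC(\gamma)\subset\cC[[s]]$, so all jets lie in $\cC$. A truncated
regular arc extends to the next order, and by changing $\omega_r$ for $r\geq 2$ we may add to
$K_r$ any element of $K_1\cC$.

\subsection{The generators}
\begin{prop}\label{prop:model}
There are an arc $\gamma$ over $\cU$ and elements $q_j,\ell_j\in\cU$ of dimension $j$, all
homogeneous, such that the rings
\[
\cR_L=\C[K,\,q_j,\,\ell_j,\,p_r\ |\ j\leq L,\ 2r\leq L]
\]
have the following properties.
\begin{enumerate}
\item[(a)] $q_0=y$ and $\ell_0=u$. The $K_r$ and $q_j$ do not involve $Y$, the $\ell_j$ are
linear in $Y$, and for $r\geq1$
\begin{gather*}
I_{r+1}-K^{3r}q_{2r-1},\quad J_r-K^{3r-1}\ell_{2r-1}\ \in\ \cR_{2r-2},\\
K_r-K^rp_r,\quad y_r-K^rq_{2r},\quad u_r-K^r\ell_{2r}\ \in\ \cR_{2r-1}.
\end{gather*}
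For $r=1$ the last three elements are $q_0$ and nonzero multiples of $q_1$ and $\ell_1$.
\item[(b)] Modulo $K$, the generators $q_j,\ell_j,p_r$ of $\cR_L$ are related to the variables
$X_j,Y_j,p_r$ with the same indices by an invertible triangular substitution over
$\C[X_0^{\pm1}]$.
\item[(c)] The specialization \eqref{eq:chart} extends to the $p_r$, preserving weights, in such
a way that $\gamma$ is regular and $\cR_L$ maps to $\cC$. The generators of $\cR_L$ other than
$K$ and $q_0$ are algebraically independent in $\cC/(K,\omega)$.
\end{enumerate}
\end{prop}

We first note some consequences of these properties for a given $L$. By (b), $\cR_L$ is a
polynomial ring and $\cR_L[K^{-1}]\cap\cU=\cR_L$. By (a), $\cR_L[K^{-1}]$ is freely generated
over $\C[K^{\pm1}]$ by integrals and jets. For $L\geq2$, we may use $K_1,y_1,u_1$ as generators
of $\cR_L$ in place of $q_0,q_1,\ell_1$. Two more consequences drive the induction.
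\begin{enumerate}
\item[(d)] A homogeneous $F\in\cU$ of dimension $e$, which involves $p_r$ only for $2r\leq L$,
is congruent modulo $K^{L+1-e}$ to an element of $\cR_L[q_0^{-1}]$.
\item[(e)] If $h\in\cR_L[q_0^{-1}]$ specializes to an element of $\cC$ modulo $K^M$, then $h$
belongs to $\cR_L$ modulo $K^M$.
\end{enumerate}
For (d), if $e\leq L$ the constant term of $F$ involves only variables of dimension at most $L$.
Express it by (b), subtract, divide by $K$ and repeat. For (e), write the constant term of $h$
as $h_1/q_0^i$ in lowest terms. If $i>0$, then $h_1$ is nonzero in $\cC/(K,\omega)$ by (c), and
the fraction has a pole at $w=0$. So $i=0$, and again we subtract, divide by $K$ and repeat.

\begin{proof}[Proof of Proposition~\ref{prop:model}]
We use induction on $L$. Steps 1 and 2 construct the new generators. Steps 3 and 4, which also
apply to $L=0$, verify (b) and (c).

\emph{Step 1: $L=2r-1$.} The integrals $I_{r+1}$ and $J_r$ specialize into $\cC$. By (d) and (e)
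they belong to $\cR_{2r-2}$ modulo $K^{3r}$ and $K^{3r-1}$ respectively. This defines
$q_{2r-1}$ and $\ell_{2r-1}$.

\emph{Step 2: $L=2r$.} For $r=1$ put $K_1=y+Kp_1$. Modulo $K$ we have $y_1\equiv X_0X_1$ and
$u_1\equiv X_0Y_1$. Also $\ell_1=K^{-2}(J_1-I_1u)\equiv-\frac4{15}X_0Y_1$, and $q_1$ is congruent
to a nonzero multiple of $X_0X_1$ by homogeneity and (b). This defines $q_2$ and $\ell_2$. On
the chart choose a unit $c$ of weight zero with $c\,dK/d\omega\equiv y$, and take
$\omega_1=c(1+K\varepsilon_1)$. This gives the value of $p_1$.

Let $r\geq2$. Since $y_1=y'K_1$ and $y_r-y'K_r$ depends only on the earlier coefficients of
$\gamma$, and similarly for $u$, the three minors
\[
\Theta_1=y_1u_r-u_1y_r,\qquad\Theta_2=u_1K_r-K_1u_r,\qquad\Theta_3=K_1y_r-y_1K_r
\]
do not depend on $K_r$. (Compare the invariant jet differentials of \cite{De}.) They are thus
already defined. They specialize into $\cC$, because the regular arc extends to order $r$.
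They satisfy
\[
K_1\Theta_1+y_1\Theta_2+u_1\Theta_3=0.
\]
The last two have dimension $r$, so by (d) they lie in $\cR_{2r-1}[q_0^{-1}]$ modulo $K^r$. The
relation gives the same for $\Theta_1$. By (e), all three lie in $\cR_{2r-1}$ modulo $K^r$. As
$K_1,y_1,u_1$ are independent variables over $\C[K]/(K^r)$, the relation is a Koszul syzygy.
Hence there are $h,h_y,h_u\in\cR_{2r-1}$, homogeneous like $K_r,y_r,u_r$, with
\begin{equation}\label{eq:koszul}
\Theta_2\equiv u_1h-K_1h_u,\qquad \Theta_3\equiv K_1h_y-y_1h\qquad \bmod K^r.
\end{equation}
Put $K_r=h+K^rp_r$. Since $K_1$ is a unit of $\cU$, the differences $y_r-h_y$ and $u_r-h_u$ are
divisible by $K^r$. This defines $q_{2r}$ and $\ell_{2r}$.

On the chart, $y_1$ has weight zero and is nonzero modulo $(K,\omega)$ by (c). So it is a unit.
Let $K_r^0$ be the coefficient of the regular extension with $\omega_r=0$. The second congruence
in \eqref{eq:koszul} gives $K_r^0-h=cK_1+K^rp^0$ with $c,p^0\in\cC$ weighted homogeneous. We
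assign to $p_r$ the value $p^0+\varepsilon_rK_1$, and the arc remains regular.

In both steps the new generators specialize into $\cC$, since the integrals and the jets do.

\emph{Step 3: property (b).} By homogeneity, modulo $K$ we have $q_L=c\,X_0^{e}X_L+\cdots$ and
$\ell_L=c'X_0^{e'}Y_L+\cdots$, where the omitted terms involve earlier variables. We have to
show that $cc'\neq0$. For reasons of dimension, the Jacobian of the generators with respect to
the variables in (b) is triangular at $o$, and $c,c'$ occur on its diagonal. By (a), it is
enough to show that the corresponding integrals and jets have a nonsingular Jacobian at $o$.

Put $n_1=\lfloor L/2\rfloor+1$ and $n_2=\lceil L/2\rceil$. At $o$ the arc is $1+s$ and $x(t)=t$.
A vector in the kernel fixes the arc to order $n_1-1$, and varies $y$ and $u$ by polynomials
$\delta y$ and $\delta u$ of degree at most $L$ which vanish to order $n_1$ at $1$. The equations
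$\delta J_j=0$ for $1\leq j\leq n_2$ read
\[
\int_0^1\delta u(t)\,(1-t)^{j-1}t^{1/2}\,dt=0,
\]
so $\delta u=0$ by Lemma~\ref{lem:interp}. The polynomial $G(t)=\delta x(1)-\delta x(t)$ has
degree at most $L+1$ and vanishes to order $n_1$ at $1$. Since
$j!\,kI_j=\int_0^K(x(K)-x(t))^j\,d\sqrt t$, the equations $\delta I_j=0$ for
$1\leq j\leq n_2+1$ read
\[
\int_0^1G(t)\,(1-t)^{j-1}t^{-1/2}\,dt=0.
\]
So $G=0$ and $\delta y=0$. Finally $\delta K_r=0$ gives $\delta p_r=0$.

\emph{Step 4: the independence in (c).} Work modulo $K$, so that the generators lie in
$\Lambda[[w]]$. Match each generator with a variable of the same weight:
\[
\begin{array}{c|cccccc}
\text{generator}&q_0&q_{2r-1}&p_r&q_{2r}&\ell_{2r-1}&\ell_{2r}\\ \hline
\text{variable}&w&t_{3r-3}&t_{3r-2}&\varepsilon_r&\tau_{3r-2}&\tau_{3r}
\end{array}
\]
Take the Jacobian determinant of the generators of $\cR_L$ with respect to these variables, and
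then set all variables except $w$ and $t_0$ to zero. The result has weight zero, so it does not
depend on $w$. Since $w$ divides $q_0$, the independence follows if this determinant is nonzero,
and we may check this with $w$ inverted.

By (b) we may then replace the generators by $X_j,Y_j,p_r$, or by the first $L+1$ coefficients
of $T$ and of $W$ together with the $p_r$. The matrix becomes block triangular. The block
$\partial p/\partial\varepsilon$ is triangular with diagonal entries $X_0$. The block
$\partial W/\partial\tau$ is invertible by Lemma~\ref{lem:pade}. After rescaling, the columns of
the block for $T$ are the first $L$ of the $C_j$, together with
\[
\tfrac12A+3z\,\frac{dA}{dz}=\frac{A+B}{288z},
\]
which comes from $\partial/\partial w$. Multiply these columns by $z$ and adjoin $A$. We obtain
a basis for the span of the first $L+2$ of the $C_j$, which is independent modulo $z^{L+2}$ by
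Lemma~\ref{lem:pade}. So this block is invertible too.
\end{proof}

\begin{cor}\label{cor:poly}
If $\mu$ vanishes on $\FZ^d_{g,n}$, then $f_\mu$ is congruent modulo $K$ to an element of $\cR_d$.
\end{cor}
\begin{proof}
Use $n$ copies of $Y$ and $\tau$. Under \eqref{eq:chart}, the function $(t_0-t_1w)f_\mu$ becomes
a sum of terms
\[
\mu\big(\FZ^d(\mathbf m,\mathbf j)\big)\ w^{\,g-3d+\sum m_i+\sum j_a},
\]
each multiplied by a monomial in $t_0^{\pm1}$, $t$ and $\tau$. The exponent is negative exactly
when \eqref{eq:ineq} holds. So $f_\mu$ specializes into $\Lambda[[w]]$. Now apply (d) and (e).
\end{proof}

\section{The choice of the arc}\label{sec:arc}
It remains to realize the arc of Proposition~\ref{prop:model} by an admissible arc. We remove
the poles of $p_r$ one at a time, in the manner of Langton's argument \cite{La}. The point is
to verify the hypothesis of Lemma~\ref{lem:lift} for the leading coefficient of a pole.

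\subsection{The contact forms}
Fix $r\geq1$, use one copy of $Y$, and write $\cR=\cR_{2r}$. The \emph{contact forms} are the
following K\"ahler differentials of $\cR[K^{-1}]$ over $\C$. First we have
\[
\iota_j(F,G)=[s^j]\big(\dot G\,dF-\dot F\,dG\big),\qquad 0\leq j<r,
\]
where $F$ and $G$ are two of $\gamma$, $y(\gamma)$, $u(\gamma)$. We abbreviate these arguments to
$K,y,u$. Next, with $dx=y\,dK+\frac23K\,dy$, we have
\[
k^{-1}d(kI_{j+1})-I_j\,dx,\qquad k^{-1}d(kJ_j)-J_{j-1}\,dx,\qquad 1\leq j\leq r.
\]
By the chain rule, all contact forms vanish on the derivations $\partial/\partial K$ and
$\partial/\partial p_j$ of $\cU$.

\begin{lem}\label{lem:contact}
There is a K\"ahler differential $\alpha$ of $\cR$ of the form
\[
\alpha=\lambda K^{-r}\iota_{r-1}(u,K)+\sum_\iota c_\iota\,\iota,\qquad \lambda\in\C^*,
\]
where the $\iota$ are contact forms, $c_\iota\in\cR[K^{-1}]$, and neither $\iota$ nor $c_\iota$
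involves $K_r$, $y_r$ or $u_r$.
\end{lem}
\begin{proof}
Say that a form has \emph{order at most $j$} if, modulo the span of the contact forms, it is a
combination of $dK_i,dy_i,du_i$ with $0\leq i\leq j$. The form $d\ell_{2r-1}$ has order at most
$r-1$. Put $p_0=K$. For $0\leq j<r$ the forms $dp_j,dq_{2j},d\ell_{2j}$ have order at most $j$,
with top parts $K^{-j}dK_j$, $K^{-j}dy_j$, $K^{-j}du_j$.

Let $\vartheta$ be a differential of $\cR$ of order at most $j<r$, with top part
$E_1dK_j+E_2dy_j+E_3du_j$. Put $E=E_1K_1+E_2y_1+E_3u_1$. Evaluating on $\partial/\partial p_j$
gives
\[
K^jE=K_1\,\vartheta(\partial/\partial p_j)\in\cU.
\]
Thus $K^jE\in\cR$. As $K,K_1,y_1,u_1$ are independent variables of $\cR$, it follows that
$K^jE\in(K_1,y_1,u_1)\cR$. After subtracting from $\vartheta$ an $\cR$-linear combination of
$dp_j,dq_{2j},d\ell_{2j}$, we may therefore assume that $E=0$. The top part is then a Koszul
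syzygy. The top part of $\iota_j(F,G)$ is $G_1dF_j-F_1dG_j$, so $\vartheta$ now has order at most
$j-1$.

Starting from $d\ell_{2r-1}$, we arrive at a differential $\alpha$ of $\cR$ which is a combination
of contact forms. We may take the whole expression homogeneous, so that it is linear in $Y$, of
degree $r$ and of dimension $2r-1$. All contact forms have positive degree. Their coefficients
thus have degree less than $r$, and do not involve $K_r,y_r,u_r$. The only contact form of degree
at most $r$ which involves these jets is $\iota_{r-1}(u,K)$. By homogeneity its coefficient is
$\lambda K^{-r}$ for some $\lambda\in\C$.

Suppose that $\lambda=0$. For $j\leq2r-2$ the element $\alpha(\partial/\partial Y_j)$ has positive
dimension, and so vanishes at $o$. This gives a linear relation among the $2r-1$ functionals
$\delta J_1,\dots,\delta J_r,\delta u_0,\dots,\delta u_{r-2}$ on the polynomials $\delta u$ of
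degree at most $2r-2$. The relation is nontrivial, because $dJ_r$ occurs in $d\ell_{2r-1}$ and in
none of the forms we subtracted. This contradicts Lemma~\ref{lem:interp}.
\end{proof}

\subsection{Removing the poles}
We now specialize $X_j$ and $Y_j$ to the coefficients of the series $y$ and $\br{v_a}$ of
Section~\ref{sec:DR}.

\begin{prop}\label{prop:arc}
There are values of $p_1,p_2,\dots$ in $\cS$ for which the arc of Proposition~\ref{prop:model} is
admissible and every $\cR_L$ maps into $\cS$.
\end{prop}
\begin{proof}
Suppose that $p_1,\dots,p_{r-1}$ have been chosen, and that the arc agrees modulo $s^r$ with an
admissible arc $\tilde\gamma$, defined by $(c_j)$. For $r=1$ we start with $c_j=0$. The integrals
lie in $\cS$ by Corollary~\ref{cor:S}, and so do the jets of order less than $r$ by
\eqref{eq:adm}. By (a) and \eqref{eq:sat}, $\cR_{2r-1}$ maps into $\cS$. Let $h$ be the image of
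$K_r-K^rp_r\in\cR_{2r-1}$, and put
\[
\Delta=[s^r]\tilde\gamma-h\in\cS.
\]
This element is independent of the $v_j$. We have to arrange that $K^r$ divides $\Delta$.

For the moment set $p_r=0$ and $u=\br{v_2}$. This gives a homomorphism $\cR_{2r}\to\cE[[K]]$, and
an arc $\gamma\equiv\tilde\gamma-\Delta s^r$ modulo $s^{r+1}$. We evaluate the form $\alpha$ of
Lemma~\ref{lem:contact} on the derivation $\partial_a$, where $a=v_1$. The value lies in
$\cE[[K]]$, because $\alpha$ is a differential of $\cR_{2r}$.

By \eqref{eq:pde1} and \eqref{eq:pde2}, the contact form of the integral $\br{zv}$ takes the value
$\br a\br v-\br{a\circ v}$, which lies in $\cS$. The form $\iota_j(F,G)$ takes the value
\begin{equation}\label{eq:value}
[s^j]\ \dot\gamma\cdot\big(G'\partial_aF-F'\partial_aG\big)(\gamma).
\end{equation}
For the pairs $(u,K)$, $(y,K)$ and $(u,y)$ the expression in parentheses equals
\[
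\br{v_1,v_2},\qquad 3\br{v_1}',\qquad y'\br{v_1,v_2}-3\br{v_1}'\br{v_2}'.
\]
The first two lie in $\cN$. The third lies in $K^{-2}\cN$, as one sees by expanding the second
equation of \eqref{eq:pde2}. If we replace $\gamma$ by $\tilde\gamma$, then \eqref{eq:value} lies
in $\cS[K^{-1}]$ by \eqref{eq:adm}. Among the terms of $\alpha$, this replacement affects only
$\iota_{r-1}(u,K)$, whose value changes by $r\Delta\br{v_1,v_2}$. Since $\lambda\neq0$, we find
that $K^{-r}\Delta\br{v_1,v_2}\in\cS[K^{-1}]+\cE[[K]]$. By \eqref{eq:sat},
\[
\Delta\br{v_1,v_2}\in\cS+K^r\cE[[K]].
\]

Suppose that $\Delta=K^j\Delta_0$ with $j<r$ and $\Delta_0\in\cS$. Using \eqref{eq:sat} once more,
$\Delta_0$ satisfies the hypothesis of Lemma~\ref{lem:lift}. Choose $c\in\mathfrak d$ congruent to
$\Delta_0$, and replace $c_{r-1}$ by $c_{r-1}-rK^jc$. This does not change $\tilde\gamma$ modulo
$s^r$, and the new $\Delta$ is divisible by $K^{j+1}$. After at most $r$ such steps we can put
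$p_r=K^{-r}\Delta\in\cS$, which completes the induction.
\end{proof}

\subsection{Completeness of the relations}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
Pixton's relation on $\Mbar_{g,n+1}$ with data $(\mathbf m;j_0,\dots,j_n)$ holds in Chow whenever
$3d-g-1-\sum m_i-\sum_{a\geq0}j_a$ is even and non-negative \cite{Pi1,PPZ,Ja1}. Up to a nonzero
scalar, it is congruent modulo $\cI$ to $C_{j_0}(0)\,\FZ^d(\mathbf m,\mathbf j)$. If
\eqref{eq:ineq} holds, one of the choices $j_0=0,1$ is allowed, and $C_{j_0}(0)=\pm1$. Thus (1)
implies (2). Clearly (2) implies (3).

Assume (3), and let $\mu$ be a functional on $\mathsf P^d$ which vanishes on $\FZ^d_{g,n}$. By
Corollary~\ref{cor:poly} and Proposition~\ref{prop:arc}, $f_\mu$ is the constant term of an
element of $\cS$. So $f_\mu=\chi(a)$ for a tautological vector $a$, and $\mu(P)=0$ by
Lemma~\ref{lem:reduce}. This holds for every such $\mu$, so $P\in\FZ^d_{g,n}$.
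\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:Mg}]
Pull back to $\Mbar_{g,1}$. This preserves tautological boundary classes and, by the projection
formula, numerical triviality. The class $\kappa_j$ pulls back to $\kappa_j-\psi_0^j$. Hence $P$
satisfies condition (3) of Theorem~\ref{thm:main} with $n=0$.
\end{proof}

\end{document}
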